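\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}

\renewcommand\P{\mathbb{P}}
\renewcommand\O{\mathcal{O}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\E{\mathcal{E}}
\newcommand\N{\mathcal{N}}
\newcommand\Pic{\mathop{\rm Pic}\nolimits}
\newcommand\Spec{\mathop{\rm Spec}\nolimits}
\newcommand\SL{\mathop{\rm SL}\nolimits}

\newcommand\main[1]{
\begin{theorem}\label{#1}
Let $X\to Q$ be a smooth double quadric over a number field $k$, such that
$Q$ contains a line over $k$ and $X$ has no isotrivial point. Suppose that
for some $P\in X(k)$ the class of $(P)-(\bar P)$ has infinite order on one of
the smooth curves $E_L$ through $P$. Then $X$ satisfies weak weak
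approximation.
\end{theorem}
}

\newcommand\second[1]{
\begin{theorem}\label{#1}
There exist a number field $k$ and a smooth double quadric $X$ over $k$, with
a rational point, such that $X$ satisfies weak approximation over every finite
extension of $k$. As $k$ varies, the quartic forms defining such threefolds are
Zariski dense in the space of all quartic forms.
\end{theorem}
}

\title{Weak approximation on double quadric threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a double cover of a split quadric threefold over a number field,
branched along a general quartic section. We prove that one sufficiently
general rational point on $X$ forces weak approximation away from finitely
many places. We also show that some of these threefolds satisfy weak
approximation at all places, over a number field and all its finite
extensions. They appear to be the first smooth, geometrically birationally
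rigid Fano varieties for which either property is known.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{double quadric} is a double cover $\pi\colon X\to Q$ of a smooth
quadric $Q\subset\P^4$, branched along the intersection of $Q$ with a quartic.
We write $x\mapsto\bar x$ for the covering involution. Above each line
$L\subset Q$ lies a curve $E_L=\pi^{-1}(L)$ of arithmetic genus $1$, and we call
a geometric point of $X$ \emph{isotrivial} if the smooth curves $E_L$ through
it have at most one $j$-invariant. A general double quadric has no such point
(Proposition \ref{general}).

A variety $X$ over a number field $k$ satisfies \emph{weak approximation} if
$X(k)$ is dense in $\prod_vX(k_v)$. It satisfies \emph{weak weak approximation}
if this holds after finitely many places are omitted. Our main result is the
following.

\main{main}

The line and the point $P$ always exist over a finite extension of $k$. By
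treating all residue characteristics, we can also dispense with the omitted
places for suitable $X$.

\second{second}

Smooth double quadrics are Fano threefolds of index $1$ and anticanonical
degree $4$; they are the hyperelliptic members of the deformation family of
quartic threefolds. Jean-Louis Colliot-Th\'el\`ene has conjectured that the
Brauer-Manin obstruction is the only obstruction to weak approximation on
rationally connected varieties \cite{ct}, and in particular that unirational
varieties satisfy weak weak approximation \cite[Conjecture 3.5.8]{serre}.
Most known cases come from group actions, from fibrations into simpler
rationally connected varieties, or from the circle method, which needs the
dimension to be large compared with the degree \cite{skinner}. None of these
is available here. Indeed, Vasily Iskovskikh \cite{isk} proved that a smooth
complex double quadric, although unirational, is birationally rigid, so it is
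birational to neither a conic bundle nor a del Pezzo fibration. We know of no
earlier proof of either form of approximation for a smooth Fano variety that
is birationally rigid over the algebraic closure.

The closest earlier results concern surfaces. Peter Swinnerton-Dyer \cite{sd}
proved weak weak approximation for smooth cubic surfaces with a rational point.
Julian Demeio, Sam Streeter, and Rosa Winter \cite{dsw} proved it for del Pezzo
surfaces of degree $2$ with a general rational point, by iterating a
construction of rational curves until the resulting parametrization reaches
the local points at almost all places. We follow the same strategy. For the
weaker question of Zariski density on Fano threefolds, see the work of Joe
Harris and Yuri Tschinkel \cite{ht} and of Ivan Cheltsov and Tschinkel
\cite{cht}.

In the next section we attach to each odd integer $m$ an endomorphism of
degree $m^2$ of the curves $E_L$. For $m=-3$ this is the classical tangent
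construction. Adam Logan, David McKinnon, and Ronald van Luijk \cite{lml},
following Richmond \cite{richmond}, used such endomorphisms on the curves that
lie above the two rulings of a quadric surface. On a quadric threefold the
lines through a point form a $\P^1$, so that each step comes with a free
parameter, and the chains of $n$ steps from a rational point form a rational
variety. We show that when $m$ is a large prime, every local point is the end of
such a chain. As in the work of J\'anos Koll\'ar and Endre Szab\'o \cite{ks},
this comes down to irreducibility statements and the Lang-Weil estimates.

Our results do not prove the conjecture for all double quadrics. The method
says nothing at places of bad reduction or with small residue field, and for
this reason the field in Theorem \ref{second} is not explicit.

\section{The elliptic curves and chains}

We first fix equations that work in every characteristic.

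\begin{define}
Let $Q\subset\P^4_\Z$ be the smooth quadric $x_0x_1+x_2x_3+x_4^2=0$, and set
$$A=x_0x_4+x_1(x_2+x_3)+x_4^2.$$
For a quartic form $F$ over any ring, let $X_F\subset\P(1,1,1,1,1,2)$ be the
double cover of $Q$ given by $w^2+Aw=F$.
\end{define}

Over a number field, a smooth quadric threefold that contains a line is
isomorphic to $Q$. Completing the square, we see that every $X$ in Theorem
\ref{main} is of the form $X_F$. The form $A$ matters only in characteristic $2$.
The definitions in this section make sense over any base, but in the statements
and proofs we let $X=X_F$ be defined over an algebraically closed field $\kappa$.

\begin{lemma}\label{invariants}
If $X$ is smooth, then $\Pic X$ is generated by $\O(1)$, the variety $X$ has no
nontrivial connected finite \'etale cover, and $H^0(X,\Omega_X^c)=0$ for
$c=1,2,3$.
\end{lemma}
\begin{proof}
The affine cone over $X$ is a complete intersection of dimension $4$ that is
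smooth away from its vertex. It is factorial by \cite[XI.3.14]{sga}, which gives
the first claim. By \cite[X.3.4]{sga}, a connected finite \'etale cover $X'\to X$
induces a finite \'etale cover of the whole cone, with coordinate ring
$\bigoplus_{i\ge0}H^0(X',\O(i))$. This cover has only one point above the vertex,
so its degree is $1$.

From $\pi_*\O_X=\O_Q\oplus\O_Q(-2)$ we get $H^1(X,\O(i))=0$ for all $i$. The
conormal and Euler sequences then give $H^0(X,\Omega^1_X)=0$. We have
$\Omega_X^3=\O(-1)$ and hence $\Omega^2_X=T_X(-1)$. By the dual sequences, a
section of $T_X(-1)$ is a derivation $\sum c_i\partial_{x_i}+\lambda\partial_w$,
with constants $c_i$ and a linear form $\lambda$, whose values on both equations
vanish on $X$. The equation of $Q$ gives $c_0=\dots=c_3=2c_4=0$. In
characteristic $2$, the coefficient of $w$ obtained from the second equation is
$c_4x_0$, so $c_4=0$ in all cases. Then $\lambda(2w+A)=0$, so $\lambda=0$.
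\end{proof}

The quadric $Q$ is the Grassmannian of Lagrangian planes in a symplectic space of
dimension $4$, and each line on $Q$ consists of the planes containing a given
vector. Thus the lines are parametrized by $\Lambda=\P^3$, and the variety of
pointed lines is a Zariski locally trivial $\P^1$-bundle over $Q$. The lines
through $z\in Q$ sweep out a cone over a smooth conic, which has vertex $z$ and
spans the tangent hyperplane at $z$.

\begin{define}
Let $\E=\{(x,L):x\in E_L\}\subset X\times\Lambda$, and let $s\colon\E\to X$ be the
projection. It is a $\P^1$-bundle, whose fibre above $y$ we denote by
$\Lambda_y$. Let $\E^\circ\subset\E$ be the open set where $E_L$ is geometrically
integral and smooth at $x$, and let $\E^*\subset\E^\circ$ be the open set where
$E_L$ is smooth.
\end{define}

The bundle $\O(1)$ has degree $2$ on $E_L$, and the smooth locus of an integral
curve $E_L$ is identified with $\Pic^1E_L$.

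\begin{define}
For an odd integer $m$, let $e_m\colon\E^\circ\to\E^\circ$ send $(x,L)$ to
$(y,L)$, where $y$ is the smooth point of $E_L$ with
$$(y)\sim(x)+\tfrac{m-1}2\big((x)-(\bar x)\big).$$
Set $t_m=s\circ e_m\colon\E^\circ\to X$.
\end{define}

On each fibre, $e_m$ is multiplication by $m$ followed by a translation. It is
therefore finite and flat of degree $m^2$ on $\E^*$, so $t_m$ is flat on $\E^*$.
If $m$ is invertible on the base, then $e_m$ is \'etale and $t_m$ is smooth on
all of $\E^\circ$.

\begin{define}
From now on, $\ell$ denotes a prime with $\ell\ge1009$, and $t=t_\ell$. For
$y\in X$, let $C_y$ be the fibre of $t\colon\E^*\to X$ above $y$.
\end{define}

Over the part of $\Lambda_y$ where $E_L$ is smooth, the curve $C_y$ is a torsor
under the $\ell$-torsion of the Jacobian of $E_L$. The computation of the linear
monodromy in the next lemma is standard; compare \cite{cojhall}.

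\begin{lemma}\label{monodromy}
Suppose that $y$ is not isotrivial.
\begin{enumerate}
\item If the characteristic is not $\ell$, then the irreducible components of
$C_y$ have distinct degrees over $\Lambda_y$.
\item If the characteristic is $\ell$, then $C_y$ has a unique component of largest
separable degree over $\Lambda_y$, and it is generically reduced along this
component.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K=\kappa(\Lambda_y)$, and let $E/K$ be the generic curve through $y$, with
origin $y$. Write the points of $L$ as $uz+v$, with $z=\pi(y)$ and $v$ on a conic.
The coefficients of $u^{2-i}$ in $A$ and of $u^{4-i}$ in $F$ are binary forms of
degree $2i$ on $\Lambda_y$. The invariants $c_4$ and $\Delta$ of $E$ (see
\cite{fisher}) are then forms of degrees $8$ and $24$. Hence at most $24$ of the
curves are singular, and $1\le\deg j\le24$.

(1) The Galois group of $K$ acts on the geometric generic fibre of
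$C_y\to\Lambda_y$ through a group $G$ of affine transformations of $\F_\ell^2$,
whose linear part $\bar G$ lies in $\SL_2(\F_\ell)$. The function $j$ has a pole of
order prime to $\ell$, so by the theory of the Tate curve $\bar G$ contains an
element of order $\ell$. It follows that $\bar G$ either fixes a line or equals
$\SL_2(\F_\ell)$. In the first case we would get a nonconstant map from $\P^1$ to
$X_0(\ell)$, which has positive genus. So $\bar G=\SL_2(\F_\ell)$, and $G$ contains
either all translations or only the trivial one. In the former case $G$ is
transitive. In the latter, the element of $G$ with linear part $-1$ is central, so
$G$ fixes its unique fixed point, and the orbits have sizes $1$ and $\ell^2-1$.

(2) As $j$ is not constant, $E$ is ordinary. Over $K^{\rm sep}$, the generic fibre
of $C_y\to\Lambda_y$ consists of $\ell$ local schemes of length $\ell$. Each is
either reduced or has a rational point. If two of them had rational points, then
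$E(K^{\rm sep})$ would contain a point of order $\ell$, and $j$ would be an
$\ell$-th power. This is impossible as $\deg j<\ell$, so at most one is nonreduced.

The Galois group permutes these $\ell$ schemes by affine transformations of
$\F_\ell$, with linear part given by its action on an $(\ell-1)$-st root of the
Hasse invariant \cite[Section 12.8]{km}. There are at least
$\lfloor\ell/12\rfloor\ge84$ supersingular $j$-invariants. We may choose one that
differs from $0$ and $1728$, from the at most $46$ branch values of $j$, and from
the at most $24$ values of $j$ at singular curves. Above it the Hasse invariant has
a simple zero, by Igusa's theorem \cite[Theorem 12.4.3]{km}, so the linear part is
all of $\F_\ell^*$. The action is therefore transitive or has orbits of sizes $1$
and $\ell-1$. The members of the large orbit are conjugate, and hence all reduced.
\end{proof}

\begin{define}\label{admissible}
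We call $X$ \emph{$\ell$-admissible} if the characteristic is not $\ell$ and
\begin{itemize}
\item[(a)] $X$ is smooth;
\item[(b)] the lines $L$ for which $E_L$ is not integral form a set of dimension
at most $1$;
\item[(c)] for every isotrivial point $y$, the curve $C_y$ is nonempty and
irreducible.
\end{itemize}
\end{define}

If $X$ is $\ell$-admissible, then for every $y$ the curve $C_y$ is nonempty and its
components have distinct degrees. In particular, no two of them can be Galois
conjugate over a field of definition of $X$ and $y$.

\begin{prop}\label{general}
Let $F$ be general. Then $X$ is smooth. It has no isotrivial point if the
characteristic is not $2$, and it is $\ell$-admissible if the characteristic is
not $\ell$.
\end{prop}
\begin{proof}
Outside characteristic $2$, condition (a) follows from Bertini's theorem. In
characteristic $2$, a singular point lies above the surface $A=0$ and satisfies
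$dF=w\,dA$ on the tangent space to $Q$. These are three conditions on $F$, so
again (a) holds. The curve $E_L$ fails to be integral exactly when
$F|_L=\alpha^2+A\alpha$ for a binary quadratic form $\alpha$. This condition has
codimension at least $2$, which gives (b).

Now fix $z\in Q$ and write $F(uz+v)=\sum_iF_i(v)u^{4-i}$, with $v$ on a conic as
before. The $F_i$ are independent binary forms of degree $2i$. In characteristic
$2$, assume for the moment that $z$ is not $z_0=(0:1:1:1:1)$. Comparing
$$dA=(x_4,\ x_2+x_3,\ x_1,\ x_1,\ x_0)$$
with the differential $(x_1,x_0,x_3,x_2,0)$ of the equation of $Q$, one checks
that $z_0$ is the only point of $Q$ where they are proportional. Hence $A|_L$ has
distinct roots for almost all lines $L$ through $z$. In characteristic $3$, we
discard those $F$ for which the coefficient of $u^2$ in $F+A^2/4$ vanishes for all
$v$; they form a set of codimension $5$.

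Fix $F_0,F_1,F_2$ such that $X$ is smooth above $z$. The lines through $z$ span
the tangent space, so for almost all of them $E_L$ is smooth above $z$. We claim
that for almost all $L$, the two-parameter family of curves obtained by varying
$F_3(v)$ and $F_4(v)$ has a smooth member and a singular member with only nodes,
so that its $j$-invariant is not constant. Outside characteristic $2$ the curve is
$w^2=g(u)$, where $\deg g\ge3$, the second derivative $g''$ is not identically
zero, and the two lowest coefficients are free. We can make $g$ separable, and we
can also give it a root of multiplicity exactly $2$. In characteristic $2$ the
curve is $w^2+a(u)w=f(u)$, and all its singular points are nodes. It is singular
above a finite root $u_0$ of $a$ if and only if $f'(u_0)^2=a'(u_0)^2f(u_0)$, which
happens for exactly one value of the constant term of $f$. This proves the claim.

Choose five such lines. The ten values of $F_3$ and $F_4$ on them are independent.
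If the points above $z$ are isotrivial, then there is a $j_0\in\kappa$ such that
each of the five curves is singular or has invariant $j_0$. For fixed $j_0$ these
are five independent conditions, so the forms $F$ in question have codimension at
least $4$. Since $\dim Q=3$, a general $X$ has no isotrivial points, except
possibly above $z_0$ in characteristic $2$.

It remains to verify (c) at those points. We have $A(z_0)=1$, and $A|_L$ is a square
for every $L$ through $z_0$. In a suitable coordinate $r$ vanishing at $z_0$, the
curve $E_L$ is
$$w^2+w=F_0+F_1r+F_2r^2+F_3r^3+F_4r^4,$$
which is smooth if and only if $F_3\ne0$. Fix $F_0$ and the point $y$ above $z_0$.
Over the space $M$ of all $(F_1,\dots,F_4)$ with $F_3\neq0$, the preimages of $y$
under $e_\ell$ form a finite \'etale cover $C\to M$. Let $E_0$ be the elliptic curve
$w^2+w=r^3$. Translating the coordinates so that $(r,w)=(a,b)\in E_0$ becomes $y$
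defines a map $(a,b)\mapsto(a^2,a,1,0)$ to $M$. It pulls $C$ back to
multiplication by $\ell$ on $E_0$, so $C$ is irreducible.

Let $\Phi$ be the affine space of forms with $F(z_0)=F_0$, and let
$\mathcal C\to\Phi$ be the family of curves $C_y$. Restriction to two distinct lines
through $z_0$ is a surjective affine map $\Phi\to\mathbb A^4\times\mathbb A^4$.
Therefore the smooth morphism
$\mathcal C\times_\Phi\mathcal C\to\Lambda_y\times\Lambda_y$ has irreducible fibres
away from the diagonal, namely affine bundles over $C\times C$. We conclude that
$\mathcal C\times_\Phi\mathcal C$ is irreducible, so the generic fibre of
$\mathcal C\to\Phi$ is geometrically irreducible. As $F_0$ and $y$ were arbitrary,
this proves (c).
\end{proof}

For the rest of this section, assume that $X$ is $\ell$-admissible. The next lemma
will be used both to leave special subvarieties and to rule out ramified covers.

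\begin{lemma}\label{divisor}
For general $x\in X$, the curve $s^{-1}(x)$ lies in $\E^\circ$ and $t$ is not
constant on it. For every prime divisor $T\subset X$, the set
$s(t^{-1}(T)\cap\E^*)$ is dense in $X$.
\end{lemma}
\begin{proof}
The general curve $E_L$ is smooth, so by (b) the complement of $\E^\circ$ has
dimension at most $2$. It therefore misses $s^{-1}(x)$ for general $x$. If $t$ were
constant on $s^{-1}(x)$, then its value would lie on all curves $E_L$ through $x$,
so it would be $x$ or $\bar x$. But on a smooth curve $E_L$ only finitely many
points $x$ are sent to $x$ or $\bar x$. This proves the first statement.

By Lemma \ref{invariants} the divisor $T$ is ample, so it meets the complete curve
$t(s^{-1}(x))$. Thus some component of $t^{-1}(T)$ dominates $X$ under $s$. Since
$e_\ell$ is \'etale, it maps this component dominantly to the irreducible variety
$s^{-1}(T)$. The latter dominates $\Lambda$, because the surface $\pi(T)$ meets
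every line. Hence our component dominates $\Lambda$ and meets $\E^*$.
\end{proof}

\begin{cor}\label{threesteps}
Let $V_0\subset X$ be a nonempty open set, and put
$V_{i+1}=t(s^{-1}(V_i)\cap\E^*)$. Then $V_3=X$.
\end{cor}
\begin{proof}
The $V_i$ are open because $t$ is flat. Their complements $Y_i$ satisfy
$$Y_{i+1}=\{y:s(C_y)\subset Y_i\}.$$
By Lemma \ref{divisor} we have $\dim Y_1\le1$.

For $y\in X$, let $D_y$ be the union of the one-dimensional components of the
closure of $s(C_y)$. Every component of $C_y$ dominates $\Lambda_y$, so $s$ can
contract it only to $y$ or $\bar y$. Almost every curve $E_L$ through $y$ therefore
contains at least $\ell^2-2$ points of $D_y$. It follows that $D_y$ is nonempty and
that $\pi(D_y)$ spans the tangent hyperplane to $Q$ at $\pi(y)$, so $D_y$
determines $\pi(y)$. For $y\in Y_2$ the curve $D_y$ is a union of components of
$Y_1$, so $Y_2$ is finite. Then $Y_2$ contains no $D_y$, so $Y_3$ is empty.
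\end{proof}

\begin{define}
Let $m_1,\dots,m_n$ be odd integers. A \emph{chain} of type $(m_1,\dots,m_n)$ from
$y_0$ to $y_n$ is a sequence of points $(y_{i-1},L_i)\in\E^*$, for $1\le i\le n$,
with $y_i=t_{m_i}(y_{i-1},L_i)$. If all $m_i$ equal $\ell$, we speak of an
\emph{$\ell$-chain} of length $n$. Let $W_n$ be the variety of these, and let
$s,t\colon W_n\to X$ give the first and last point.
\end{define}

The chains of any given type form a tower over $X$ of open subsets of
$\P^1$-bundles. Thus $W_n$ is smooth and irreducible, and the chains of a given type
that start at a given point form a smooth rational variety over the field of
definition of that point. Both $s$ and $t$ are smooth on $W_n$, and we have
$W_1=\E^*$ and $W_{n+n'}=W_n\times_XW_{n'}$.

The first half of the following proof adapts an argument of Zhiyu Tian \cite{tian}
on free rational curves.

\begin{prop}\label{integral}
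For large $n$, the generic fibre of $(s,t)\colon W_n\to X\times X$ is geometrically
integral.
\end{prop}
\begin{proof}
We first show that $(s,t)$ is generically smooth. For a point $\omega$ of $W_n$, let
$H(\omega)$ be the space of pairs $(\alpha,\beta)$ of cotangent vectors at $s(\omega)$
and $t(\omega)$ with $s^*\alpha=t^*\beta$. Both projections are injective on
$H(\omega)$; call their images $H_s(\omega)$ and $H_t(\omega)$. For a concatenation
$\omega\omega'$ we have $(\alpha,\gamma)\in H(\omega\omega')$ if and only if there is
a $\beta$ with $(\alpha,\beta)\in H(\omega)$ and $(\beta,\gamma)\in H(\omega')$. Hence
\begin{equation}\label{concat}
H(\omega\omega')\cong H_t(\omega)\cap H_s(\omega').
\end{equation}
The dimension of $H$ at the generic point of $W_n$ is therefore nonincreasing in
$n$. Say it equals $c$ for $n\ge n_0$, and suppose $c>0$.

For $n\ge n_0$, equation (\ref{concat}) gives $H_t(\omega)=H_s(\omega')$ at the generic
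point of $W_n\times_XW_{n_0}$. This subspace is defined over both $\kappa(W_n)$ and
$\kappa(W_{n_0})$, which are linearly disjoint over $\kappa(X)$. So it is defined over
$\kappa(X)$, and comes from a saturated subsheaf $\N\subset\Omega^1_X$ of rank $c$
that does not depend on $n$. Comparing $W_n$ with $W_{n+1}=W_n\times_XW_1$, we find
$s^*\N=t^*\N$ at the generic point of $\E$. As $s$ and $t$ are smooth on $\E^\circ$,
both sides are saturated subsheaves of $\Omega^1_{\E^\circ}$, so they agree on
$\E^\circ$. Write $\det\N=\O(a)$. On a general curve $s^{-1}(x)$ the bundle $s^*\O(1)$
is trivial, while $t^*\O(1)$ has positive degree by Lemma \ref{divisor}. We conclude
that $a=0$, so $\det\N$ gives a nonzero section of $\Omega^c_X$. This contradicts
Lemma \ref{invariants}. Thus $c=0$, which is what we wanted.

Now extend the ground field to an algebraic closure of $\kappa(X)$, and let $W_n'$ be
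the variety of $\ell$-chains that start at the resulting generic point. For $n\ge n_0$
the map $t\colon W'_n\to X$ is dominant and separable. Let $X_n$ be the normalization
of $X$ in the algebraic closure of its function field in that of $W_n'$, and let $d_n$
be the degree of $X_n\to X$. We must show that $d_n=1$ for large $n$. Consider the
normal finite covers
$$Z=X_n\times_{X,s}\E^*\qquad\text{and}\qquad Z'=\E^*\times_{t,X}X_{n+1}$$
of $\E^*$. Clearly $Z$ is integral. The generic fibre of $t\colon\E^*\to X$ is smooth
and irreducible, and no two of its geometric components are conjugate. It is therefore
geometrically integral, so $Z'$ is integral as well. The generic fibre of
$W_{n+1}'\to Z$ is geometrically integral, being a base change of that of
$W'_n\to X_n$. Hence the function field of $Z$ contains that of $X_{n+1}$. So $Z$
dominates $Z'$, and $d_{n+1}\le d_n$.

Suppose $d_{n+1}=d_n>1$. Then $Z$ and $Z'$ are isomorphic over $\E^*$. By Lemma
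\ref{invariants} and purity of the branch locus, $X_{n+1}\to X$ is branched along some
prime divisor $T$, so $Z'$ is branched along $t^{-1}(T)\cap\E^*$. On the other hand,
$Z$ is \'etale above $s^{-1}(V)$ for some nonempty open $V\subset X$. This contradicts
Lemma \ref{divisor}. Thus $d_n$ decreases strictly until it reaches $1$.
\end{proof}

\section{Proof of the main theorem}

We use the Lang-Weil estimates \cite{lw} in the following form. For every morphism of
schemes of finite type over $\Z$ there is a $q_0$ such that, for $q\ge q_0$, the fibre
above an $\F_q$-point has an $\F_q$-point as soon as it has a geometrically irreducible
component. Below, $\O$ denotes the ring of integers of a finite extension of some
$\Q_p$, possibly ramified, and $\F_q$ denotes its residue field.

\begin{lemma}\label{stepback}
Let $X=X_F$ be smooth over $\O$, and suppose that its special fibre is
$\ell$-admissible or has no isotrivial point. If $q$ exceeds a bound depending only on
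$\ell$, then $t\colon\E^*(\O)\to X(\O)$ is surjective.
\end{lemma}
\begin{proof}
Let $y\in X(\O)$ have reduction $\tilde y$. By Lemma \ref{monodromy} and Definition
\ref{admissible}, the smooth locus of $C_{\tilde y}$ has a geometrically irreducible
component over $\F_q$. Note that this includes the case $p=\ell$. Applying the Lang-Weil
estimates to the universal family, we find a smooth $\F_q$-point on $C_{\tilde y}$.
The flat morphism $t$ is smooth at this point, so Hensel's lemma lifts it to a point
above $y$.
\end{proof}

\begin{prop}\label{local}
Let $R$ be a domain of finite type over $\Z$, and let $\mathcal F$ be a quartic form over
$R$ such that the geometric generic fibre of $\mathcal X=X_{\mathcal F}$ is
$\ell$-admissible. Then there are integers $n_1,q_1$ and a nonempty open set
$U\subset\mathcal X$, dense in the generic fibre, with the following property.

Suppose $q\ge q_1$, and let $F$ be a quartic form over $\O$ whose reduction is the image
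of $\mathcal F$ under a homomorphism $R\to\F_q$. Let $x,y\in X_F(\O)$, and assume that
the reduction of $x$ lies in $U$. Then for every $n\ge n_1$ there is an $\ell$-chain of
length $n$ over $\O$ from $x$ to $y$.
\end{prop}
\begin{proof}
The conditions in Definition \ref{admissible} are constructible \cite[9.7.7]{ega}, so
after localizing $R$ we may assume that all fibres of $\mathcal X$ are $\ell$-admissible.
Choose $n_0$ for which Proposition \ref{integral} holds on the generic fibre. There is a
nonempty open set $N_0\subset\mathcal X\times_R\mathcal X$ above which the smooth locus
of $(s,t)\colon W_{n_0}\to\mathcal X\times_R\mathcal X$ has nonempty, geometrically
irreducible fibres. Let $U$ be the image of $N_0$ under the first projection. Apply the
construction of Corollary \ref{threesteps} in the second factor to obtain open sets
$N_1,N_2,N_3$. By that corollary, $N_3=U\times_R\mathcal X$.

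Denote reduction by a tilde, and set $y_3=y$. Suppose that $i\in\{1,2,3\}$ and that
$y_i\in X_F(\O)$ satisfies $(\tilde x,\tilde y_i)\in N_i$. The points
$\omega\in C_{\tilde y_i}$ with $(\tilde x,s(\omega))\in N_{i-1}$ form a nonempty open
subset of $C_{\tilde y_i}$. All its components are geometrically irreducible, by
admissibility. These open sets are fibres of a single morphism of finite type, so they
have $\F_q$-points once $q$ exceeds a bound independent of $F$, $x$, and $y$. Since $t$
is smooth, such a point lifts to a point $(y_{i-1},L)\in\E^*(\O)$ with
$t(y_{i-1},L)=y_i$ and $(\tilde x,\tilde y_{i-1})\in N_{i-1}$.

After three steps we have $(\tilde x,\tilde y_0)\in N_0$. For large $q$ there is an
$\F_q$-point of $W_{n_0}$ above this pair at which $(s,t)$ is smooth, and it lifts to a
chain from $x$ to $y_0$. This proves the statement for $n=n_1=n_0+3$. For larger $n$,
first apply Lemma \ref{stepback} to $y$ a total of $n-n_1$ times.
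\end{proof}

\begin{lemma}\label{dense}
Under the hypotheses of Theorem \ref{main}, the set $X(k)$ is Zariski dense.
\end{lemma}
\begin{proof}
By specialization, $(P)-(\bar P)$ has infinite order on the generic curve $E_L$ through
$P$. Let $\Sigma\subset X$ be the closure of the union of the smooth curves $E_L$ through
$P$; it is an irreducible surface. The rational curves $L\mapsto t_m(P,L)$, for odd $m$,
are defined over $k$ and their union is dense in $\Sigma$, so $\Sigma(k)$ is dense in
$\Sigma$. The irreducible threefold $M=s^{-1}(\Sigma)\cap\E^*$ therefore has a dense set
of rational points. It dominates $\Lambda$, because $\pi(\Sigma)$ meets every line. It also
contains the pair $(P,L)$ of the hypothesis, so $(x)-(\bar x)$ has infinite order at its
generic point. Hence the union of the $e_m(M)$ is dense in $\E$, and the lemma follows.
\end{proof}

We restate the main theorem for convenience.

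\main{main2}

\begin{proof}
Take $\ell=1009$. We first check that $X$ is $\ell$-admissible, for which only (b) is at
issue. A two-dimensional family of lines covers $Q$. If the curves $E_L$ in such a family
were not integral, then their components would cover $X$ by rational curves of
anticanonical degree $1$. This is impossible in characteristic $0$, where a general
member of a covering family is free and so has anticanonical degree at least $2$.

Apply Proposition \ref{local} to a model of $X$ over a ring of $S$-integers of $k$. By
Lemma \ref{dense} there is a point $x\in U(k)$. Enlarge $S$ so that for all $v\notin S$
the residue field has at least $q_1$ elements and $x$ reduces into $U$. Let $W$ be the
variety of $\ell$-chains of length $n_1$ that start at $x$. Then
$t\colon W(k_v)\to X(k_v)$ is surjective for all $v\notin S$. The variety $W$ is smooth
and rational over $k$, so it satisfies weak approximation. It follows that $t(W(k))$ is
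dense in $\prod_{v\notin S}X(k_v)$.
\end{proof}

\section{Approximation at all places}

To prove Theorem \ref{second} we choose $X$ and $x$ so that Proposition \ref{local}
applies at every finite place. This is made possible by the following case of a theorem of
Laurent Moret-Bailly \cite[Th\'eor\`eme 1.3]{mb}.

\begin{theorem}[Moret-Bailly]\label{moret}
Let $k_0$ be a number field and $N$ a positive integer. Let $U$ be a smooth separated scheme
of finite type over $\O_{k_0}[1/N]$, with nonempty fibres and geometrically irreducible
generic fibre. For each place $v$ dividing $N$, let $\Omega_v\subset U(k_{0,v})$ be a
nonempty open set. Then there are a finite extension $k$ of $k_0$ in which all these $v$
split completely, and a point of $U(\O_k[1/N])$ that lies in $\Omega_v$ under every
$k_0$-embedding $k\to k_{0,v}$.
\end{theorem}

Proposition \ref{local} does not apply to $\ell$-chains at the places above $\ell$, so we
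will use two primes.

\second{second2}

\begin{proof}
Set $\ell=1009$ and $\ell'=1013$. Let $R$ be the polynomial ring over $\Z$ in the
coefficients of a quartic form, and let $\mathcal X\to\Spec R$ be the universal double
quadric. Its points are pairs $(F,x)$ with $x\in X_F$. For $p$ prime or $0$, let
$\mathcal X_p$ be its base change to $R/pR$. By Proposition \ref{general}, we may apply
Proposition \ref{local} to $\mathcal X_p$ with the prime $\ell$ if $p\ne\ell$, and with the
prime $\ell'$ if $p=\ell$. We obtain integers $n_p,q_p$ and an open set
$U_p\subset\mathcal X_p$. We shrink $U_p$ so that $X_F$ is smooth for all $(F,x)\in U_p$.
For $p=\ell$ we also require that $X_F$ have no isotrivial point, and that $q_\ell$ exceed
the bound of Lemma \ref{stepback}.

Put $a=n_\ell$ and $U'_\ell=U_\ell$. For $p\ne\ell$, let $U'_p\subset\mathcal X_p$ be the
set of starting points of $\ell'$-chains of length $a$ that end in $U_p$. This set is open and
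nonempty, because the maps giving the first and last point of a chain are flat in every
characteristic. Above each point of $U_p'$ the chains in question form a smooth, geometrically
irreducible variety. After increasing $q_p$, we may therefore assume that it has a point above
every element of $U'_p(\F_q)$ with $q\ge q_p$.

Choose $N$ divisible by $\ell$ and by all primes less than $q_0$, and such that $U_0'$ has
nonempty fibres over $\Z[1/N]$. Choose a totally imaginary number field $k_0$ such that, for
each prime $p\mid N$ and each place $v$ above $p$, the residue field $\F_v$ has at least $q_p$
elements and $U'_p(\F_v)$ is nonempty. Let $\Omega_v$ be the set of points of $U'_0(k_{0,v})$
that extend to integral points of $\mathcal X$ with reduction in $U'_p$. It is open, and it is
nonempty by Hensel's lemma. Theorem \ref{moret} now gives a number field $k$ and a pair
$(F,x)$ over $k$. Set $X=X_F$, and let $b$ be the maximum of $n_0$ and the $n_p$ with $p\mid N$.

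Let $k'$ be any finite extension of $k$, and let $W$ be the variety of chains that start at $x$
and consist of $a$ steps of type $\ell'$ followed by $b$ steps of type $\ell$. We claim that for
every finite place $v$ of $k'$, every $y\in X(k'_v)$ is the last point of an element of $W(k'_v)$.
Let $p$ be the residue characteristic if it divides $N$, and let $p=0$ otherwise. Then $(F,x)$
reduces into $U'_p$, and the residue field has at least $q_p$ elements.

Suppose first that $p\ne\ell$. By the choice of $U_p'$ and Hensel's lemma, there is an
$\ell'$-chain of length $a$ from $x$ to a point that reduces into $U_p$. Proposition \ref{local}
joins this point to $y$ by an $\ell$-chain of length $b$. Now suppose that $p=\ell$. Applying
Lemma \ref{stepback} a total of $b$ times, we find an $\ell$-chain of length $b$ from some point
$y'$ to $y$. Proposition \ref{local} joins $x$ to $y'$ by an $\ell'$-chain of length $a$. This
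proves the claim.

In particular the map $W\to X$ is dominant, so the image of $W(k'_v)$ is dense in $X(k'_v)$ at the
infinite places too, as these are all complex. Since $W$ is smooth and rational, it satisfies weak
approximation over $k'$, and hence so does $X$. Finally, before choosing $N$ we may remove from
$U_0'$ the preimage of any proper closed subset of $\Spec R$. The forms $F$ obtained in this way
are therefore Zariski dense.
\end{proof}

\end{document}
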